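\documentclass[letterpaper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]

\newcommand{\sce}{\mathsf{sc}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\E}{\mathbb{E}}

\title{Lower Bounds for Online Bin Packing in $d$ Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the online packing of $d$-dimensional boxes into unit cubes. The known algorithms have asymptotic competitive ratios that are exponential in $d$, while the known lower bounds for unrestricted algorithms are small constants. We show that the exponential dependence is necessary: every online algorithm, even a randomized one, has a ratio of at least $(15/14)^d$. For the online packing of $d$-dimensional vectors, we raise the lower bound from $\Omega(d/\log^2 d)$ to $(d-1)/4$, which matches First Fit up to a constant factor.
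\end{abstract}

\section{Introduction}

Bin packing is one of the oldest problems in the study of approximation and online algorithms. In its classical form, items with sizes in $(0,1]$ have to be placed in as few unit bins as possible. After five decades of work, its online version is understood quite precisely: the best asymptotic competitive ratio of a deterministic algorithm lies between $1.542$ and $1.579$~\cite{BBDEL18,BBDEL21}. In applications such as container loading and the placement of virtual machines, however, an item is not described by a single number. This has led to a large literature on multidimensional bin packing, which is surveyed in~\cite{CKPT17}.

There are two standard ways to pass to $d$ dimensions. In \emph{box packing}, also called geometric bin packing, an item is an axis-parallel box, a bin is the cube $[0,1]^d$, and the boxes in a bin must not overlap. In \emph{vector packing}, an item is a vector in $[0,1]^d$, and the vectors in a bin must sum to at most $1$ in every coordinate. In the online version of either problem, each item has to be packed for good before the next one is shown. An algorithm is judged by the ratio between the number of bins it uses and the offline optimum, on inputs whose optimum is large.

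Our main subject is box packing. Coppersmith and Raghavan~\cite{CR89} gave the first online algorithms for it in 1989. Csirik and van Vliet~\cite{CV93} then obtained the ratio $h_\infty^d$, where $h_\infty\approx 1.691$ is the limiting ratio of the one-dimensional Harmonic algorithm. This value is known to be optimal for algorithms that keep only a bounded number of bins open~\cite{CV93,ES05}, but that lower bound says nothing about an algorithm that may return to any of its bins. A basic question has therefore remained open: \textit{Must the competitive ratio of online box packing grow exponentially with the dimension?}

Previous work leaves a very wide gap. The lower bounds for unrestricted algorithms are about $1.91$ for $d=2$ and slightly above $2$ for $d=3$; see~\cite{GV94,Eps19,CKPT17}. To our knowledge, no published lower bound on the asymptotic ratio tends to infinity with $d$. (For the offline problem, Ray and Sandeep~\cite{RS23} prove a computational hardness of $d^{1-\epsilon}$.) More is known for vector packing. First Fit has ratio $d+0.7$~\cite{GGJY76}. Azar, Cohen, Kamara and Shepherd~\cite{ACKS13} proved a lower bound of $\Omega(d^{1-\epsilon})$, and the strongest bound we know of is the $\Omega(d/\log^2 d)$ of Balogh, Cohen, Epstein and Levin~\cite{BCEL21}. We prove lower bounds of $(15/14)^d$ for boxes and $(d-1)/4$ for vectors. Hence, with or without randomization, the optimal ratio is $2^{\Theta(d)}$ for boxes and $\Theta(d)$ for vectors. We do not determine the constants hidden in these two expressions.

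The plan of our main proof comes from the lower bound of Seddighin and Seddighin~\cite{SS25} for the online assignment of chores; Song, Tao, Wang and Zhang~\cite{STWZ25} use a similar recursion. They design a scenario for $i$ agents that can be launched after an arbitrary past, because it moves to a new scale at which the past is of no help. The scenario for $i+1$ agents calls it again and again until a budget is reached. We follow this plan with dimensions in place of agents, and with scales that shrink exponentially. The new ingredient is a hidden random measure on the bin, which lets us show that the losses in different dimensions multiply.

\section{Preliminaries}

In box packing, an item is given by its side lengths $(s_1,\ldots,s_d)\in(0,1]^d$. When it arrives, the algorithm chooses a bin and a position $(x_1,\ldots,x_d)$ with $0\le x_j\le 1-s_j$. From then on, the item occupies the open set $\prod_{j=1}^d (x_j,x_j+s_j)$ in that bin. The sets occupied in one bin must be disjoint. As in the standard model~\cite{CV93,ES05}, boxes are not rotated and are never moved after they are placed. In vector packing, the algorithm only chooses a bin. In both problems, all bins remain available forever and the running time is unrestricted.

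For a finite sequence $\sigma$ of items, let $\ALG(\sigma)$ be the number of bins that the algorithm uses, and let $\OPT(\sigma)$ be the smallest number of bins that can hold $\sigma$. The \emph{(asymptotic) competitive ratio} of the algorithm is
\begin{equation}\label{eq:ratio}
\lim_{n\to\infty}\ \sup_{\sigma:\ \OPT(\sigma)\ge n}\ \frac{\E[\ALG(\sigma)]}{\OPT(\sigma)},
\end{equation}
where the expectation is over the random choices of the algorithm. The sequence $\sigma$ does not depend on these choices.

We use the easy direction of Yao's principle~\cite{Yao77}. Suppose that $\sigma$ is drawn from a distribution with finite support, and that every deterministic algorithm uses at least $W$ bins in expectation. Then, by averaging, for every randomized algorithm there is a sequence $\sigma$ in the support with $\E[\ALG(\sigma)]\ge W$.

\section{Lower Bound of $(15/14)^d$ for Box Packing}

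Recall that the ratio $h_\infty^d<1.692^d$ is achievable~\cite{CV93}. In this section we show that only the base of this exponential can be improved. Besides the recursion of~\cite{SS25}, the proof draws on two known ideas. The first is to choose item sizes by bisection, which appears in earlier lower bounds for bin packing~\cite{BBDEL21} and underlies the hardness of learning a threshold online~\cite{Lit88}. The second is to bound the contents of a bin by a product of one-dimensional weights, as Fekete and Schepers~\cite{FS04} do for offline packing.

\begin{theorem}\label{thm:box}
For every $d\ge1$, every deterministic or randomized algorithm for online $d$-dimensional box packing has competitive ratio at least $(15/14)^d$.
\end{theorem}

\begin{proof}
Fix a positive integer $K$. We build a random input that always fits in $(K+4)^d$ bins, and on which every deterministic algorithm uses at least $(15K/14)^d$ bins in expectation. The input does not depend on the decisions of the algorithm.

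At the outset, we draw hidden numbers $y_1,\ldots,y_d$ independently and uniformly from $(1/6,1/5)$. For each coordinate $j$ we maintain an open interval $I_j$ containing $y_j$, which we call its \emph{window}. Initially $I_j=(1/6,1/5)$. A \emph{query} to coordinate $j$ compares $y_j$ with the midpoint of $I_j$, and replaces $I_j$ by the half that contains $y_j$. Ties have probability zero and are ignored. Windows are never reset.

The construction looks at the hidden numbers only through queries and uses no other randomness. The \emph{history} at a given moment is the list of the answers received so far. It determines everything that the construction has done up to that moment. The event that a given history occurs is exactly the event that $(y_1,\ldots,y_d)$ lies in the product of the corresponding windows. Therefore,
\begin{equation}\label{eq:uniform}
\text{given the history, the $y_j$ are independent and each $y_j$ is uniform in its window $I_j$.}
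\end{equation}
In particular, the two answers to a query are equally likely, whatever happened before it.

We define scenarios $\sce(1),\ldots,\sce(d)$ recursively, where $\sce(i)$ produces a sequence of $i$-dimensional boxes. Every side will be either \emph{short}, with length in $(1/6,1/5)$, or \emph{long}, with length in $(4/5,5/6)$. The \emph{weight} of a box $b$ with exactly $k$ short sides is $w(b)=7^{-k}$. Scenario $\sce(i)$ can be started after any history, and it has the following guarantees.
\begin{enumerate}[label=(\alph*)]
\item It queries only the coordinates $1,\ldots,i$. At the moment a box is produced, the following holds for every $j\le i$. If side $j$ is short, its length is the midpoint of $I_j$. If side $j$ is long, its length is $1-s$, where $s$ is the left endpoint of $I_j$.
\item It produces at least $K^i$ and at most $(10K)^i$ boxes. These boxes can always be packed in $(K+4)^i$ copies of $[0,1]^i$.
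\item Given the history at its start, the expected total weight of its boxes is at least $(15K/14)^i$.
\end{enumerate}

\medskip\noindent\emph{The first scenario.}
Scenario $\sce(1)$ sets a counter to zero, and repeats the following pattern as long as the counter is below $K$.
\begin{itemize}
\item Let $s$ be the midpoint of $I_1$. Produce five items of length $s$, and then query coordinate $1$.
\item If $y_1<s$, add $1$ to the counter.
\item If $y_1>s$, produce five items of length $1-s$ and add $5$ to the counter.
\end{itemize}
Guarantee (a) holds because the answer $y_1>s$ makes $s$ the left endpoint of $I_1$. The items of a pattern fit in one bin if $y_1<s$, since $s<1/5$, and they fit in five bins otherwise. Thus the counter bounds the number of bins needed, and its final value lies between $K$ and $K+4$. The number $T$ of patterns lies between $K/5$ and $K$, and each pattern has five or ten items. This proves (b).

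Whether the $t$-th pattern takes place is determined by the history before it. Given any such history, the pattern adds $3$ to the counter in expectation. Summing over $t=1,\ldots,K$, the expected final value of the counter is $3\,\E[T]$, and so
\begin{equation}\label{eq:patterns}
\E[T]\ge K/3.
\end{equation}
Here expectations are conditioned on the history at the start of the scenario. In the same way, each pattern that takes place has expected weight $5\cdot\frac17+\frac12\cdot5=\frac{45}{14}$. The expected total weight is therefore at least $\frac{45}{14}\cdot\frac K3=\frac{15K}{14}$, which is (c).

\medskip\noindent\emph{From $\sce(i)$ to $\sce(i+1)$.}
We use the same pattern, and replace each of its items by a complete new run of $\sce(i)$. To \emph{run $\sce(i)$ with thickness $\ell$} means to run $\sce(i)$ from the current windows and, whenever it produces a box, to produce at once that box with an additional last side of length $\ell$. Each run of $\sce(i+1)$ sets its own counter to zero, and repeats the following pattern as long as this counter is below $K$.
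\begin{itemize}
\item Let $s$ be the midpoint of $I_{i+1}$. Run $\sce(i)$ five times in a row with thickness $s$, and then query coordinate $i+1$.
\item If $y_{i+1}<s$, add $1$ to the counter.
\item If $y_{i+1}>s$, run $\sce(i)$ five more times with thickness $1-s$ and add $5$ to the counter.
\end{itemize}
A run of $\sce(i)$ does not change $I_{i+1}$. Hence (a) holds for side $i+1$, and it holds for the other sides by induction.

For (b), the scenario runs $\sce(i)$ between $K$ and $10K$ times, which gives the bounds on the number of boxes. Let $n=(K+4)^i$. By induction, the boxes of one run with thickness $\ell$ fit in $n$ slabs of the form $[0,1]^i\times[0,\ell]$. If $y_{i+1}<s$, the pattern consists of $5n$ slabs of thickness $s<1/5$, and we stack them in $n$ bins. If $y_{i+1}>s$, it consists of $5n$ slabs of thickness $s$ and $5n$ slabs of thickness $1-s$, and we pair them up in $5n$ bins. In both cases we use $n$ bins for each unit added to the counter, so $(K+4)n$ bins suffice in total.

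For (c), let $W=(15K/14)^i$. By induction, every run of $\sce(i)$ has expected weight at least $W$, regardless of the history that precedes it. Appending a short side divides the weight by $7$, and appending a long side leaves it unchanged. By~\eqref{eq:uniform}, the last five runs of a pattern take place with probability $1/2$. Thus, given the history at its start, a pattern has expected weight at least
\[
5\cdot\frac W7+\frac12\cdot 5W=\frac{45}{14}\,W.
\]
The counter behaves exactly as in $\sce(1)$, so~\eqref{eq:patterns} still holds. The expected weight of $\sce(i+1)$ is therefore at least $\frac{45}{14}W\cdot\frac K3=(15K/14)^{i+1}$.

\medskip\noindent\emph{The cost of the algorithm.}
The input $\sigma$ is a single run of $\sce(d)$. It makes a bounded number of queries, so its distribution has finite support. Fix a deterministic algorithm. We show that its expected number of bins is at least the expected weight of $\sigma$.

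Let $\delta_z$ denote the unit mass at $z$. For each coordinate $j$, define a probability measure on $[0,1]$ by
\[
\mu_j=\frac17\left(2\delta_{y_j}+\delta_{1/3}+\delta_{1/2}+\delta_{2/3}+2\delta_{1-y_j}\right),
\]
and let $\mu=\mu_1\times\cdots\times\mu_d$. For a box $b$ of the input, let $R(b)\subseteq[0,1]^d$ be the set that it occupies in the packing of the algorithm. The sets occupied in one bin are disjoint, so their measures add up to at most $1$. Hence, for every value of the hidden numbers,
\begin{equation}\label{eq:measure}
\ALG(\sigma)\ge\sum_{b\in\sigma}\mu(R(b)).
\end{equation}

Now fix $t$, and condition on a history $H$ with which the $t$-th box is produced. This history determines the first $t$ boxes. It therefore determines the $t$-th box $b$ and the set $R(b)=J_1\times\cdots\times J_d$. We consider each open interval $J_j$ separately, using guarantee (a).
\begin{itemize}
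\item Suppose that side $j$ is long. Then $J_j=(x,x+1-s)$ with $0\le x\le s$, and $s<y_j<1/5$. The interval $J_j$ contains $(s,1-s)$, which contains all five atoms of $\mu_j$. Thus $\mu_j(J_j)=1$.
\item Suppose that side $j$ is short and that $J_j$ contains one of the points $1/3$, $1/2$, $2/3$. Then $\mu_j(J_j)\ge1/7$.
\item Suppose that side $j$ is short and that $J_j$ contains none of these points. Write $J_j=(x,x+s)$, where $s$ is the midpoint of $I_j$. Since $s>1/6$, the interval $J_j$ does not fit in $(1/3,1/2)$ or in $(1/2,2/3)$. So it lies in $(0,1/3)$ or in $(2/3,1)$. In the first case $x\le 1/3-s<1/6$, so $J_j\supseteq(1/6,s)$, and $J_j$ contains $y_j$ whenever $y_j<s$. In the second case, by symmetry, $J_j$ contains $1-y_j$ whenever $y_j<s$. By~\eqref{eq:uniform} we have $\Pr[y_j<s\mid H]=1/2$, and hence $\E[\mu_j(J_j)\mid H]\ge\frac12\cdot\frac27=\frac17$.
\end{itemize}
Given $H$, the value $\mu_j(J_j)$ depends only on $y_j$. By the independence in~\eqref{eq:uniform},
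\[
\E[\mu(R(b))\mid H]=\prod_{j=1}^d\E[\mu_j(J_j)\mid H]\ge w(b).
\]
We multiply by the probability of $H$ and sum over all $H$ and $t$. Together with~\eqref{eq:measure} and guarantee (c), this gives
\begin{align*}
\E[\ALG(\sigma)]&\ge\E\Big[\sum_{b\in\sigma}w(b)\Big]\\
&\ge(15K/14)^d.
\end{align*}

By Yao's principle and guarantee (b), every randomized algorithm has an input $\sigma$ in the support with
\[
\frac{\E[\ALG(\sigma)]}{\OPT(\sigma)}\ge\left(\frac{15}{14}\cdot\frac{K}{K+4}\right)^d.
\]
This input has at least $K^d$ boxes, each of volume more than $6^{-d}$, so $\OPT(\sigma)\ge(K/6)^d$. Letting $K$ tend to infinity shows that the ratio~\eqref{eq:ratio} is at least $(15/14)^d$.
\end{proof}

\section{Lower Bound of $(d-1)/4$ for Vector Packing}

For vectors, a factor of order $\log^2 d$ separates the lower bound of~\cite{BCEL21} from the ratio $d+0.7$ of First Fit~\cite{GGJY76}. We now remove this factor. As in the online coloring bound of Halld\'orsson and Szegedy~\cite{HS94}, the offline bin of an item is kept secret until the item has been packed. As in~\cite{ACKS13}, two items are made incompatible by setting an entry close to $1$ against a small positive entry. The improvement comes from spacing these entries exponentially. With such a spacing, two coordinates suffice to let a later item select any interval out of an arbitrarily long list of earlier items.

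\begin{theorem}\label{thm:vector}
For every $d\ge1$, every deterministic or randomized algorithm for online $d$-dimensional vector packing has competitive ratio at least $\lfloor d/2\rfloor/2\ge(d-1)/4$.
\end{theorem}

\begin{proof}
Let $p=\lfloor d/2\rfloor$. We assume that $p\ge2$, as the claim is trivial otherwise. Fix an integer $q>p$, and set $N=q^p$ and $\epsilon=1/(2p)$. We build a random input that always fits in $N$ bins with $p$ items in each, and on which an online algorithm can rarely put a third item in a bin.

Order the strings in $\{0,\ldots,q-1\}^p$ lexicographically, and let $\rho(a)\in\{1,\ldots,N\}$ be the rank of the string $a$. The input has $p$ phases. Phase $i$ presents one item $(i,b)$ for every string $b$, in lexicographic order. We draw hidden shifts $r_1,\ldots,r_p$ independently and uniformly from $\{0,\ldots,q-1\}$. The \emph{label} of the item $(i,b)$ is the string obtained from $b$ by adding $r_i$ modulo $q$ to its $i$-th symbol. In each phase, every string is the label of exactly one item.

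For $j<i$, we say that $(i,b)$ \emph{accepts} $(j,a)$ if their labels agree in the first $i-1$ symbols. For fixed $(i,b)$ and $j$, this condition prescribes the first $i-1$ symbols of $a$ and leaves the others free. Hence the ranks of the accepted strings $a$ form an interval of integers, which we denote by $[\ell_j,u_j]$. This interval depends only on $i$, $b$, $j$ and $r_j$. The vector of the item $(i,b)$ is defined as follows.
\begin{itemize}
\item In the coordinates $2i-1$ and $2i$, its entries are $1-\epsilon^{\rho(b)}$ and $1-\epsilon^{N+1-\rho(b)}$.
\item For each $j<i$, in the coordinates $2j-1$ and $2j$, its entries are $\epsilon^{u_j}/p$ and $\epsilon^{N+1-\ell_j}/p$.
\item All its other entries are zero.
\end{itemize}
Note that the vectors of the first $i$ phases depend only on $r_1,\ldots,r_{i-1}$.

We first compute the optimum. Two items of phase $i$ cannot share a bin, because both exceed $1/2$ in coordinate $2i$. So at least $N$ bins are needed, and no bin holds more than $p$ items. On the other hand, the $p$ items with a common label fit together. To see this, let $(j,a)$ be one of them. Each later one accepts $(j,a)$, so its interval satisfies $\ell_j\le\rho(a)\le u_j$. Its entries in the coordinates $2j-1$ and $2j$ are thus at most $\epsilon^{\rho(a)}/p$ and $\epsilon^{N+1-\rho(a)}/p$. There are fewer than $p$ later items, and the earlier ones are zero in these two coordinates. Hence both sums are at most $1$. It follows that $\OPT(\sigma)=N$ for every outcome $\sigma$.

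Next, if $j<i$ and $(i,b)$ does not accept $(j,a)$, then these two items cannot share a bin. Indeed, if $\rho(a)>u_j$, their sum in coordinate $2j-1$ is
\begin{align*}
1-\epsilon^{\rho(a)}+\epsilon^{u_j}/p&\ge1+\epsilon^{u_j}\left(1/p-\epsilon\right)\\
&>1.
\end{align*}
If $\rho(a)<\ell_j$, their sum in coordinate $2j$ is at least $1+\epsilon^{N+1-\ell_j}(1/p-\epsilon)>1$.

Now fix a deterministic algorithm. Call an item $(i,b)$ \emph{lucky} if it is the second item placed in its bin, and its label agrees in the $i$-th symbol with the label of the first item $(j,a)$ of that bin. In this situation $j<i$, so the agreement means that $b_i+r_i\equiv a_i\pmod q$. The decisions of the algorithm up to the end of phase $i$ are determined by $r_1,\ldots,r_{i-1}$, and $r_i$ is independent of these shifts. Thus every item is lucky with probability at most $1/q$, and the number $Z$ of lucky items satisfies $\E[Z]\le pN/q$.

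Suppose that a bin receives at least three items, and let $j<i<k$ be the phases of the first three. The third item accepts the first two, so all three labels agree in the first $k-1$ symbols, and in particular in the $i$-th. The second item of the bin is therefore lucky. Hence at most $Z$ bins hold more than two items, and counting all the items gives $pN\le2\,\ALG(\sigma)+pZ$. Taking expectations,
\[
\E[\ALG(\sigma)]\ge\frac p2\left(1-\frac pq\right)N.
\]
Since $\OPT(\sigma)=N=q^p$, the theorem follows from Yao's principle by letting $q$ tend to infinity.
\end{proof}

\end{document}
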